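\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathcal T}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathbb X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\RT}{\boldsymbol{RT}}
\newcommand{\uu}{\mathsf u}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\newcommand{\zz}{\mathsf z}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\sig}{\boldsymbol\sigma}
\newcommand{\ttau}{\boldsymbol\tau}
\newcommand{\zzeta}{\boldsymbol\zeta}
\newcommand{\pphi}{\boldsymbol\phi}
\newcommand{\ddiv}{\nabla{\cdot}}
\newcommand{\Div}{\operatorname{Div}}
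\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cba}{\sigma_{\rm ba}}

\title[Optimality of adaptive least-squares methods]{On the optimality of adaptive least-squares finite element methods for elliptic and parabolic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study adaptive least-squares finite element methods whose refinement indicators are the cell contributions to the minimized functional. We treat second-order elliptic problems, possibly indefinite, on bisection meshes, and parabolic problems on locally refined prismatic space-time meshes. For piecewise analytic data, we prove that the standard adaptive loop converges linearly for every bulk parameter. We next show that it is instance optimal, and hence attains every possible algebraic rate, when the bulk parameter is small. Neither a fine initial mesh nor an interior node property is needed. For arbitrary square-integrable data, instance optimality holds once a data refinement step is added, and it cannot hold uniformly for the unmodified loop. The proofs combine patchwise flux equilibration with a duality argument.
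\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the adaptive approximation of the parabolic problem
\begin{equation}\label{eq_strong}
\left\{
\begin{array}{rcll}
\partial_t u-\ddiv(A\nabla u)+\bb{\cdot}\nabla u+cu&=&f&\text{ in }(0,T)\times\Omega,\\
u&=&0&\text{ on }(0,T)\times\partial\Omega,\\
u(0)&=&u_0&\text{ in }\Omega,
\end{array}
\right.
\end{equation}
where $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded Lipschitz polytope. We also consider the \emph{stationary case}, in which the time variable and the initial condition are omitted. It includes the Poisson equation and, for $c=-k^2$, the Helmholtz equation.

Least-squares methods \cite{CLMM,FK} introduce the flux $\sig=-A\nabla u$ and minimize
\[
\eta^2=\|f-\partial_tu_h-\ddiv\sig_h-\bb{\cdot}\nabla u_h-cu_h\|^2+\|\sig_h+A\nabla u_h\|^2+\|u_0-u_h(0)\|^2
\]
over a finite element space, all norms being $L^2$ norms. On every mesh, $\eta$ is equivalent to the error, and $\eta^2$ is a sum of computable cell contributions $\eta_K^2$. The \emph{natural adaptive method}, which goes back at least to \cite{BMM}, refines the cells with the largest $\eta_K$. With D\"orfler marking \cite{Dor}, these cells carry a prescribed fraction $\theta$ of $\eta^2$.

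Whether this method converges at optimal rates is a long-standing question, see the survey \cite{Bri}. Convergence without a rate is shown in \cite{FP,GS21}. Linear convergence is obtained in \cite{CPB} for the lowest-order approximation of the two-dimensional Poisson problem, with piecewise constant data, a fine initial mesh, and a \emph{large} parameter $\theta$. The theory of optimal rates \cite{Ste07,CFPP}, however, needs a \emph{small} parameter. Optimal rates have therefore been proved only after replacing $\eta_K$ by mesh-weighted residual indicators \cite{CP,Car}. The difficulty is that $\eta_K$ also records errors created elsewhere, so that splitting $K$ may just distribute $\eta_K^2$ among its children. Recent optimality results for Galerkin methods with non-residual estimators \cite{BDFGPS,CDGV} concern indicators obtained by local postprocessing, which $\eta_K$ is not.

Less is known for parabolic problems. Optimal rates are available for space-time wavelet schemes \cite{SS} and for adaptivity in time alone \cite{Fei}. For finite element methods that adapt in both space and time, convergence without a rate is proved in \cite{KMSS,GS21}. To the best of our knowledge, no space-time finite element loop of the form solve--estimate--mark--refine has been shown to converge at optimal rates.

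We answer both questions. Let $\TT_\ell$ be the meshes of the natural adaptive method, and let the data be piecewise analytic. For every $\theta\in(0,1]$, we prove the \emph{linear convergence}
\begin{subequations}
\begin{equation}\label{eq_intro_lin}
\eta(\TT_{\ell+n})\le C\rho^n\eta(\TT_\ell)\qquad\forall\ell,n\ge0,
\end{equation}
with $\rho<1$. For small $\theta$, we prove the \emph{instance optimality}, in the sense of \cite{DKS},
\begin{equation}\label{eq_intro_opt}
\eta(\TT_\ell)\le C\min\big\{\eta(\TT)\ \big|\ \#\TT-\#\TT_0\le(\#\TT_\ell-\#\TT_0)/C\big\}.
\end{equation}
\end{subequations}
In the stationary case, the polynomial degree is arbitrary. In the parabolic case, we use the prismatic elements of \cite{GS24} with spatial degree at least $d+1$, and a refinement that halves the mesh size and quarters the time step.

Our approach comes from the a posteriori analysis of the Helmholtz equation by Chaumont-Frelet, Ern, and Vohral\'ik \cite{CEV}. They localize the residual by patchwise flux equilibration \cite{DM,BS}. They then control the remaining, nonlocal part of the error on arbitrary meshes by duality, through a factor that measures how well dual solutions can be approximated, see also \cite{DS}. We equilibrate in space-time, and we change the approximation factor so that it may disregard a few cells. The new factor is small on \emph{all} meshes. Duality then shows that a large residual on $m$ cells always comes with a large residual on $O(m)$ cells that have been refined only a few times. The marking cannot avoid these cells for long, and this yields \eqref{eq_intro_lin}.

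Section~\ref{sec_setting} gives the setting and the main results. Section~\ref{sec_equi} is devoted to equilibration and Section~\ref{sec_dual} to the approximation factor. We analyze the adaptive loop in Section~\ref{sec_loop} and conclude in Section~\ref{sec_concl}. Appendix~\ref{sec_app} contains auxiliary results on meshes and data.

\section{Setting and main results}\label{sec_setting}

\subsection{Least-squares formulation}

Let $Q:=(0,T)\times\Omega$, or $Q:=\Omega$ in the stationary case, where everything that refers to time is to be deleted. We call $\{0\}\times\Omega$ the \emph{bottom} of $Q$. A \emph{field} is a real, scalar- or vector-valued $L^2$ function on $Q$, possibly paired with an $L^2$ function on the bottom. The inner product and norm of fields are $(\cdot,\cdot)$ and $\|\cdot\|$. For $\vv=(v,\ttau)$, we set $\Div\vv:=\partial_tv+\ddiv\ttau$ and
\begin{gather*}
X:=\{\vv\in L^2(0,T;H^1_0(\Omega))\times L^2(Q)^d\ |\ \Div\vv\in L^2(Q)\},\\
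G\vv:=(v,\nabla v,\ttau,\Div\vv;v(0)),\qquad
L\vv:=(\Div\vv+\bb{\cdot}\nabla v+cv,\ \ttau+A\nabla v;\ v(0)).
\end{gather*}
The trace $v(0)\in L^2(\Omega)$ exists since $\partial_tv\in L^2(0,T;H^{-1}(\Omega))$. The norm of $X$ is $\|G\vv\|$.

We assume that $A$, $\bb$, and $c$ are constant on each cell of the initial mesh and that $A$ is symmetric positive definite. In the stationary case, we also assume that the homogeneous problem has only the zero solution. Eliminating $\ttau$ and using standard elliptic or parabolic theory, one sees that $L$ is an isomorphism from $X$ onto $Y:=L^2(Q)\times L^2(Q)^d\times L^2(\Omega)$, cf.\ \cite{GS21}. The exact solution $\uu=(u,\sig)$ is given by $L\uu=F:=(f,\boldsymbol 0;u_0)\in Y$.

\subsection{Meshes}

Fix a conforming simplicial mesh of $\Omega$ satisfying the matching condition for newest-vertex bisection of \cite{Ste08}.

In the stationary case, this mesh is $\TT_0$. The \emph{cells} of level $j$ are the closed simplices obtained by $j$ bisections, and $h_j:=2^{-j/d}$. A \emph{mesh} is a finite conforming partition of $\overline Q$ into cells.

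In the parabolic case, $\TT_0$ is the product of a partition of $[0,T]$ with the simplicial mesh. The children of a prism $J\times D$ are the products of the four quarters of $J$ with the $2^d$ simplices obtained from $D$ by $d$ rounds of bisection. Here $h_j:=2^{-j}$, and distances refer to the metric $|x-x'|+|t-t'|^{1/2}$. A \emph{mesh} is a finite partition of $\overline Q$ into cells in which the levels of touching cells differ by at most one. Hanging nodes are thus allowed. Faces of the form $\{t\}\times D$ are \emph{horizontal}, and the others are \emph{lateral}.

In both cases, the cells of level $j$ form a conforming partition $\KK_j$. For $K\in\KK_j$, the diameter is comparable to $h_K:=h_j$. We write $\|\cdot\|_K$ for the norm of a field over $K$, including its face on the bottom if there is one. A cell is \emph{split} in a mesh $\TT$ if it strictly contains a cell of $\TT$. The number $N(\TT)$ of split cells is a fixed multiple of $\#\TT-\#\TT_0$. The \emph{depth} of a cell $I$ below $\TT$ is the number of generations between $I$ and the cell of $\TT$ that contains it, and zero if $I$ is split. An \emph{interface} is an intersection of codimension one of two cells of a mesh. We use two properties.
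\begin{itemize}
\item[(M1)] In any mesh, touching cells have boundedly different levels, and a cell at distance less than $c_0h_K$ from $K$ touches $K$. Likewise, $\dist(K,\partial Q)$ is zero or at least $c_0h_K$. The cells containing a given point are connected through interfaces containing that point.
\item[(M2)] For $\MM\subset\TT$, there is a coarsest mesh ${\tt refine}(\TT,\MM)$ finer than $\TT$ in which the cells of $\MM$ are split. For every newly split cell $I$, some $K\in\MM$ satisfies $h_K\le h_I$ and $\dist(I,K)\le Ch_I$.
\end{itemize}
Property (M1) follows from shape regularity and the Lipschitz character of $\Omega$. For bisection, (M2) is proved in \cite[Section~5]{Ste08}. For prisms, the level condition says precisely that any cell of level $j-1$ touching a split cell of level $j$ is split, and (M2) follows by summing a geometric series.

\subsection{Discrete solution}

Let $\PP_p$ be the polynomials in $x$ of degree at most $p$, let $\PP^t_q$ be those in $t$ of degree at most $q$, and let $\RT_p:=(\PP_p)^d+x\PP_p$. We set
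\begin{alignat*}{2}
\XX&:=\PP_p\times\RT_{p-1},\quad p\ge1,&&\text{(stationary case)},\\
\XX&:=(\PP^t_q\otimes\PP_p)\times(\PP^t_{q-1}\otimes\RT_p),\quad q\ge1,\ p\ge d+1,\qquad&&\text{(parabolic case)},
\end{alignat*}
and $X(\TT):=\{\vv\in X\ |\ \vv|_K\in\XX\ \forall K\in\TT\}$. These spaces are nested under refinement. The discrete solution $\uu_\TT$ minimizes $\|F-L\vv_h\|$ over $X(\TT)$. Its residual $r_\TT:=L(\uu-\uu_\TT)$ satisfies
\begin{equation}\label{eq_orth}
(r_\TT,L\vv_h)=0\qquad\forall\vv_h\in X(\TT).
\end{equation}
We put $\eta_K:=\|r_\TT\|_K$ and $\eta(\TT;\cS)^2:=\sum_{K\in\cS}\eta_K^2$ for $\cS\subset\TT$. The estimator $\eta(\TT):=\|r_\TT\|$ is equivalent to the error $\|G(\uu-\uu_\TT)\|$. We also need the local best-approximation errors
\[
e_K(\vv):=\min_{\ww\in\XX}\|G(\vv-\ww)\|_K,\qquad E(\vv;\cS)^2:=\sum_{K\in\cS}e_K(\vv)^2.
\]

\subsection{Data oscillation}

On each $K_0\in\TT_0$, fix a finite-dimensional space $W$ of fields that contains $L\XX$. We require its members to be real analytic near $K_0$ and, for the second part, near the bottom face of $K_0$. On descendants of $K_0$, the same letter denotes the restrictions. Let
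\[
\osc_K:=\min_{w\in W}\|F-w\|_K,\qquad\osc(\TT)^2:=\sum_{K\in\TT}\osc_K^2.
\]
Then $\osc(\TT)\le\eta(\TT)$, and $\osc(\TT)$ does not increase under refinement. The data are \emph{piecewise analytic} if $W$ can be chosen to contain $F$ on each initial cell. We then make this choice, so that the oscillation vanishes.

For general data, we use the tree algorithm of \cite{BD,Bin}. Give each cell $K$ the priority $(\sum_{I\supseteq K}\osc_I^{-2})^{-1}$, where $I$ runs over $K$ and its ancestors. The priority is zero if $\osc_K=0$. Starting from $\TT_0$, repeatedly replace a cell of largest priority by its children, ignoring the mesh conditions. Let $Z_1,Z_2,\dots$ be the cells replaced in this way.

\subsection{Adaptive method}

\begin{defi}[Natural adaptive method]\label{def_algo}
Let $\theta\in(0,1]$. For $\ell=0,1,\dots$, compute $\uu_{\TT_\ell}$ and sort the cells of $\TT_\ell$ by decreasing $\eta_K$, with ties broken arbitrarily. Let $\MM_\ell$ be the shortest initial segment such that
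\begin{equation}\label{eq_dorfler}
\eta(\TT_\ell;\MM_\ell)^2\ge\theta\,\eta(\TT_\ell)^2,
\end{equation}
and set $\TT_{\ell+1}:={\tt refine}(\TT_\ell,\MM_\ell)$. In the variant \emph{with data refinement}, one then takes the next $\#\MM_\ell$ terms of $(Z_i)$ in turn, and updates $\TT_{\ell+1}$ by applying {\tt refine} to each term that is not yet split.
\end{defi}

We abbreviate $r_\ell:=r_{\TT_\ell}$, $\eta_\ell:=\eta(\TT_\ell)$, and $\eta_\ell(\cS):=\eta(\TT_\ell;\cS)$.

\subsection{Approximation of dual solutions}

For $\phi\in Y$, the dual solution $\xi_\phi\in X$ is defined by $(L\vv,L\xi_\phi)=(L\vv,\phi)$ for all $\vv\in X$, that is, $L\xi_\phi=\phi$. For $R\ge1$, we introduce the approximation factor
\begin{equation}\label{eq_Cba}
\Cba(R):=\sup_{\TT,\TT',\phi}\ \min_{\BB}\frac{E(\xi_\phi;\TT'\setminus\BB)}{\|\phi\|}.
\end{equation}
Here $\TT$ is any mesh, $\TT'$ is $\TT$ or a finer mesh, and $\phi\ne0$ belongs to $W$ on each cell of $\TT$. If $\phi$ is nonzero on $m$ cells of $\TT$, the minimum runs over the sets $\BB\subset\TT'$ of at most $Rm$ cells, all of depth at most $R$ below $\TT$. The choice $\BB=\emptyset$ would give an analog of the factor in \cite{CEV}.

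\subsection{Main results}

Constants may depend on $Q$, $\TT_0$, the coefficients, the degrees, and $W$. They do not otherwise depend on the data or on the meshes. In statements on the adaptive method, they may also depend on $\theta$.

\begin{theo}[Linear convergence]\label{th_lin}
For every $\theta\in(0,1]$, there are $\delta\in(0,1)$ and $n_\star\in\mathbb N$ such that, with or without data refinement,
\begin{equation}\label{eq_contr}
\osc(\TT_\ell)\le\delta\eta_\ell\quad\Longrightarrow\quad\eta_{\ell+n_\star}^2\le(1-\delta^2)\eta_\ell^2.
\end{equation}
In particular, \eqref{eq_intro_lin} holds for piecewise analytic data.
\end{theo}

\begin{theo}[Instance optimality]\label{th_opt}
There is $\theta_\star>0$, independent of the data and of $W$, with the following property. Let $\theta<\theta_\star$. Assume either that the data are piecewise analytic, or that $F\in Y$ is arbitrary and data refinement is used. Then there is $C_{\rm opt}$ such that, for every $n\ge0$ and every mesh $\TT$,
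\begin{equation}\label{eq_opt}
C_{\rm opt}N(\TT)\le N(\TT_n)\quad\Longrightarrow\quad\eta_n\le C_{\rm opt}\,\eta(\TT).
\end{equation}
\end{theo}

\begin{coro}[Optimal rates]\label{cor_rates}
Let $s>0$ and $|\uu|_s:=\sup_{N\ge0}(N+1)^s\min_{N(\TT)\le N}\eta(\TT)$. Under the assumptions of Theorem~\ref{th_opt}, we have $\eta_n\le C_s|\uu|_s(\#\TT_n)^{-s}$. For piecewise analytic data, $\#\TT_n$ can be replaced by the cumulative size $\sum_{\ell\le n}\#\TT_\ell$.
\end{coro}

These statements are proved in Section~\ref{sec_loop}. They rest on the following result, which is established in Section~\ref{sec_dual}.

\begin{theo}[Approximation factor]\label{th_cba}
We have $\Cba(R)\to0$ as $R\to\infty$.
\end{theo}

The last result, proved in Appendix~\ref{sec_app}, explains the alternative in Theorem~\ref{th_opt}.

\begin{prop}[Rough data]\label{prop_rough}
Consider the Poisson problem and any $\theta\in(0,1)$. Without data refinement, no constant $C_{\rm opt}$ satisfies \eqref{eq_opt} for all $f\in L^2(\Omega)$.
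\end{prop}

\begin{rema}[Meaning of the benchmark]
By Proposition~\ref{prop_rec} below, $\eta(\TT)$ is equivalent to $E(\uu;\TT)$. The method thus competes with the best \emph{discontinuous} approximation of $\uu$ on the best mesh. In the parabolic case, $\eta_n$ controls the error on $u$ in $L^2(0,T;H^1_0(\Omega))\cap H^1(0,T;H^{-1}(\Omega))$.
\end{rema}

\section{Localization of the residual by flux equilibration}\label{sec_equi}

We work with the scaled norm
\[
|\vv|_K:=h_K^{-1}\|v\|_K+\|\nabla v\|_K+\|\ttau\|_K+h_K\|\Div\vv\|_K.
\]
The substitution $x=h_K\hat x$, $t=h_K^2\hat t$, $v=h_K\hat v$, $\ttau=\hat\ttau$ maps $K$ and its neighbors to shape-regular cells of unit size. It removes the weights from $|\vv|_K$, and it mult$\,$iplies $|\vv|_K$ and the $L^2$ norm of $v$ on a horizontal face by the same factor. For a simplex $D$, let $\beta_D\in\PP_{d+1}$ be the product of its barycentric coordinates, normalized to have integral one.

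\subsection{Cellwise estimates}

\begin{lemm}[Local best approximation]\label{lem_cell}
Let $\vv\in X$, and let $\vv_K\in\XX$ realize $e_K(\vv)$. For every field $\psi$ that is constant on $K$ and constant on its bottom face, we have
\begin{align}
|\vv-\vv_K|_K&\le Ce_K(\vv),\label{eq_cell1}\\
e_K(\vv)&\le C\big(\|G\vv-\psi\|_K+h_K\|G\vv\|_K\big).\label{eq_cell2}
\end{align}
\end{lemm}

\begin{proof}
Let $\zz=(z,\zzeta)$ be the difference of $\vv$ and an element of $\XX$. If $z$ has zero mean on $K$, then
\begin{equation}\label{eq_poinc}
h_K^{-1}\|z\|_K\le C\big(\|\nabla z\|_K+\|\zzeta\|_K+h_K\|\Div\zz\|_K\big).
\end{equation}
In the stationary case, this is Poincar\'e's inequality. On a prism $J\times D$ of unit size, let $a(t):=\int_Dz\beta_D$. Then $\|z-a\|_K\le C\|\nabla z\|_K$ and $a'=\int_D(\beta_D\Div\zz+\zzeta{\cdot}\nabla\beta_D)$, which gives \eqref{eq_poinc}. If $K$ has a bottom face, the same argument gives \eqref{eq_poinc} without the mean condition, once $\|z(0)\|_{L^2(D)}$ is added on the right. If it has none, the first component of $\vv-\vv_K$ has zero mean by optimality. This proves \eqref{eq_cell1}.

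For \eqref{eq_cell2}, let bars denote means. Let $w$ be affine in $x$ and independent of $t$, with $\overline w=\overline v$ and $\nabla w=\overline{\nabla v}$. Fix a point $x_K$ of the simplex and take
\[
\zz:=\vv-\big(w,\ \overline\ttau+\overline{\Div\vv}\,(x-x_K)/d\big).
\]
By \eqref{eq_poinc}, both $|\zz|_K$ and $\|\Div\zz\|_K$ are bounded by the right-hand side of \eqref{eq_cell2}. It remains to bound $z(0)=(v(0)-\overline{v(0)})+y$ on a bottom face, where $y:=\overline{v(0)}-w$ is affine. At unit size, apply Green's formula with the test function $\beta_Dy$ times the linear function of $t$ that vanishes at the top of $K$. This gives $|\int_Dz(0)\beta_Dy|\le C|\zz|_K\|y\|_{L^2(D)}$. Since $\|y\|_{L^2(D)}^2\le C\int_D\beta_Dy^2$, we obtain
$\|y\|_{L^2(D)}\le C(|\zz|_K+\|v(0)-\overline{v(0)}\|_{L^2(D)})$.
\end{proof}

\subsection{Equilibrated reconstruction}

For $\cS\subset\TT$, let $\cS^+$ be obtained by adding five layers of touching cells of $\TT$ to $\cS$. By (M1), $\#\cS^+\le C\#\cS$. In the stationary case, the next result is essentially that of \cite{Vee,EGSV}. Related space-time interpolation operators are constructed in \cite{StSt,GS24}.

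\begin{prop}[Reconstruction]\label{prop_rec}
For every mesh $\TT$ and $\vv\in X$, there is $\vv_h\in X(\TT)$ with
\[
\|G(\vv-\vv_h)\|_K\le CE(\vv;\{K\}^+)\qquad\forall K\in\TT.
\]
\end{prop}

\begin{proof}
We start from the local best approximations $\vv_K=(v_K,\ttau_K)$, $K\in\TT$.

\emph{Step 1 (jumps).} Let $\Sigma$ be an interface between $K$ and $K'$, scaled to unit size. Let $y$ be the jump of the normal component, that is, $(\ttau_K-\ttau_{K'}){\cdot}\boldsymbol n$ if $\Sigma$ is lateral and $v_K-v_{K'}$ if it is horizontal. Extend the polynomial $y$ and multiply it by a bubble function of $\Sigma$ supported in $K\cup K'$. Apply Green's formula with this test function to $\vv-\vv_K$ on $K$ and to $\vv-\vv_{K'}$ on $K'$. As $\Div\vv\in L^2(Q)$, the traces of $\vv$ cancel, and \eqref{eq_cell1} gives
\[
\|y\|_{L^2(\Sigma)}\le C(e_K(\vv)+e_{K'}(\vv)).
\]
The trace inequality in $x$ and \eqref{eq_cell1} give the same bound for $v_K-v_{K'}$ on lateral interfaces, and for $v_K$ on lateral boundary faces.

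\emph{Step 2 (averaging).} We construct $\vv^c=(v^c,\ttau^c)\in X(\TT)$. On each lateral interface, we keep the normal component of the flux from the cell of lower level, or from either cell if the levels agree. We impose it on the other cell by changing only the degrees of freedom of that face. This defines $\ttau^c$.

In the stationary case, $v^c$ is zero at the boundary Lagrange nodes and is the average of the $v_K$ at the other nodes. In the parabolic case, we proceed by increasing level. At a Lagrange node of a cell of level $j$, the value is zero if the node is on the lateral boundary. It is the value already defined if the node lies in a cell of lower level; we call such a node constrained. Otherwise it is the average over the cells of level $j$ containing the node. The intersection of a cell with a cell of lower or equal level, or with the lateral boundary, is a union of its subfaces. Hence $v^c$ is continuous and satisfies the boundary condition.

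Constraints do not propagate. Indeed, let a node of $K\in\KK_j$ lie in a cell $K'\in\TT$ of level $j-1$. Its value depends only on the nodes of $K'$ on the subface shared by $K'$ and the parent of $K$. Each of these lies in a cell of $\TT$ of level at least $j$, hence in none of level at most $j-2$, and so it is not constrained.

By (M1), every nodal value of $v^c-v_K$ is therefore bounded by a sum of boundedly many of the jumps of Step~1. Consequently, $|\vv-\vv^c|_K$ is bounded by the errors $e_{K'}(\vv)$ on two layers of cells around $K$. This is not yet sufficient, because $|\cdot|_K$ contains the divergence with the weight $h_K$.

\emph{Step 3 (local right inverses).} For $K\in\TT$, set $\iota_K:=1_K/|K|$. We claim that each of the following functions $g$ equals $\Div\ww$ for some $\ww\in X(\TT)$ supported in the cells touching $K$, with scaled norm at most $Ch_K\|g\|$. The bound follows by scaling from the constructions.

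(a) \emph{A polynomial $g\in\Div\XX$ with zero mean on $K$, extended by zero.} In the stationary case, this is a standard property of Raviart--Thomas functions with zero normal trace. On $K=[t_0,t_1]\times D$, take the first component $w:=\beta_D\int_{t_0}^t\int_Dg$. It vanishes on $\partial K$, and it is admissible because $p\ge d+1$. Then $g-\partial_tw$ has zero mean on $D$ for every $t$, and the stationary construction applies.

(b) \emph{The function $\iota_K-\iota_{K'}$ if $K$ and $K'$ share a full face, and $\iota_K$ if $K$ has a face on $\partial Q$.} For a lateral face, take its lowest-order Raviart--Thomas function, constant in time. For a horizontal face, take $\beta_D$ times a hat function in time as first component. Normalize the flux through the face, and correct by (a).

(c) \emph{The function $\iota_K-\iota_{K'}$ if the interface is a proper part of a face $\Sigma$ of $K$.} The children of the parent of $K'$ that touch $\Sigma$ belong to $\TT$, since they touch $K$. They are connected through full faces. On $K$, use the function from (b). Continue it into the children that have a face in $\Sigma$, by their lowest-order Raviart--Thomas functions or by a linear decay in time. After correction by (a), the divergence is $\iota_K$ minus a convex combination of the functions $\iota_I$ of these children. We conclude by (b).

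\emph{Step 4 (equilibration).} Take cutoff functions equal to one on $K$ and supported within distance $c_0h_K/2$ of $K$, and divide them by their sum. By (M1), this gives a partition of unity $(\chi_K)_{K\in\TT}$ with $h_K|\nabla\chi_K|+h_K^2|\partial_t\chi_K|\le C$. Let $\pi$ be the cellwise $L^2$ projection onto $\Div\XX$, and set
\[
g_K:=\pi\Div\big(\chi_K(\vv-\vv^c)\big).
\]
This function is supported in the cells $K'$ touching $K$, and $h_K\|g_K\|\le C\sum_{K'}|\vv-\vv^c|_{K'}$. These cells are connected through interfaces. If $K$ does not touch $\partial Q$, then $g_K$ has integral zero. Otherwise, one of the cells $K'$ has a face on $\partial Q$. In both cases, Step~3 provides $\ww_K\in X(\TT)$, supported in two layers around $K$, with $\Div\ww_K=g_K$ and scaled norm at most $Ch_K\|g_K\|$.

Define $\vv_h:=\vv^c+\sum_K\ww_K$. Then $|\vv-\vv_h|_K\le CE(\vv;\{K\}^+)$, and $\vv_h$ is equilibrated:
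\[
\Div\vv_h=\Div\vv^c+\pi\Div(\vv-\vv^c)=\pi\Div\vv.
\]
Thus $\|\Div(\vv-\vv_h)\|_K\le e_K(\vv)$. On a bottom face, an inverse inequality finally gives $\|(v-v_h)(0)\|_{L^2(D)}\le e_K(\vv)+C|\vv_K-\vv_h|_K$.
\end{proof}

\begin{coro}[Localized residual]\label{cor_loc}
There is $C_0\ge1$, independent of the data and of $W$, such that for every mesh $\TT$, every $\cS\subset\TT$, and every $\vv\in X$,
\begin{equation}\label{eq_loc}
|(r_\TT,L\vv)|\le C_0\big(\eta(\TT;\cS^+)\|L\vv\|+\eta(\TT)E(\vv;\TT\setminus\cS)\big).
\end{equation}
\end{coro}

\begin{proof}
By \eqref{eq_orth} and Proposition~\ref{prop_rec}, the left-hand side is at most $C\sum_K\eta_KE(\vv;\{K\}^+)$. For $K\notin\cS^+$, the patch $\{K\}^+$ contains no cell of $\cS$. Apply the Cauchy--Schwarz inequality separately on $\cS^+$ and on its complement, and use $E(\vv;\TT)\le\|G\vv\|\le C\|L\vv\|$.
\end{proof}

\section{Bound on the approximation factor}\label{sec_dual}

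We show that $GL^{-1}$ almost preserves sparsity in the Haar basis. This is a form of the compressibility used for adaptive wavelet methods \cite{CDD}, expressed in the language of band-dominated operators \cite{RRS}.

\subsection{Banded operators}

Two cells $I$ and $I'$ are \emph{$R$-near} if their levels differ by at most $R$ and $\dist(I,I')\le R\min(h_I,h_{I'})$. A cell has at most $C(R)$ cells that are $R$-near.

\begin{lemm}[Depth of nearby cells]\label{lem_depth}
The depths of two $R$-near cells below any mesh differ by at most $C(R)$.
\end{lemm}

\begin{proof}
Let $I$ lie $n$ generations below $K\in\TT$. If $n\ge C(R)$, every point of $I'$ is at distance less than $c_0h_K$ from $K$. By (M1), the cells of $\TT$ meeting $I'$ touch $K$, and their levels exceed that of $K$ by at most $C$. Hence $I'$ has depth at least $n-R-C$.
\end{proof}

Let $P_j$ replace a field by its means on the cells of $\KK_j$ and on their bottom faces. Set $\Pi^0:=P_1$ and $\Pi^j:=P_{j+1}-P_j$ for $j\ge1$. For $I\in\KK_j$, let $\Pi_I:=1_I\Pi^j$. The $\Pi_I$ are mutually orthogonal projections whose sum is the identity.

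A bounded operator $M$ between spaces of fields is \emph{banded} if, for some $R$, we have $\Pi_IM\Pi_{I'}=0$ unless $I$ and $I'$ are $R$-near. Let $\fA$ be the class of norm limits of banded operators. It is closed under sums, products, and adjoints. It is also closed under inversion, because $M^{-1}=(M^*M)^{-1}M^*$ and $(M^*M)^{-1}$ is given by a Neumann series. It contains every compact operator $M$, as the limit of $P_jMP_j$. Finally, it contains the multiplications by matrices that are constant on the initial cells, since these commute with each $\Pi_I$.

\subsection{The model solution operator}

For $\lambda\ge0$ and $\phi=(\pphi;v_0)\in L^2(Q)^d\times L^2(\Omega)$, let $S_\lambda\phi:=\nabla v$, where $v$ vanishes on the lateral boundary and
\[
(\lambda^2+\partial_t-\Delta)v=\ddiv\pphi,\qquad v(0)=v_0.
\]
The energy identity reads
\begin{equation}\label{eq_energy}
\tfrac12\|v(T)\|^2+\lambda^2\|v\|^2+\|\nabla v\|^2=\tfrac12\|v_0\|^2-(\pphi,\nabla v).
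\end{equation}
Thus $\lambda\|v\|+\|\nabla v\|\le C\|\phi\|$. The adjoint is $S_\lambda^*\boldsymbol\psi=(-\nabla y;y(0))$, where $y$ solves the backward problem $(\lambda^2-\partial_t-\Delta)y=-\ddiv\boldsymbol\psi$ with $y(T)=0$.

We need one regularity result. On a bounded Lipschitz domain, $-\Delta$ is an isomorphism from $H^{5/4}(\Omega)\cap H^1_0(\Omega)$ onto $H^{-3/4}(\Omega)$, see \cite{JK}. By interpolation,
\begin{equation}\label{eq_JK}
\|\nabla z\|_{H^{1/4}(\Omega)}\le C\|\nabla z\|_{L^2(\Omega)}^{3/4}\|\Delta z\|_{L^2(\Omega)}^{1/4}
\qquad\text{if }z\in H^1_0(\Omega),\ \Delta z\in L^2(\Omega).
\end{equation}

\begin{lemm}[Smoothing and decay]\label{lem_S}
For all $\lambda>0$, all $j\ge0$, and all cells $I,I'$, we have
\begin{subequations}
\begin{align}
\|(1-P_j)(S_0-S_\lambda)\|&\le C(\lambda h_j)^{1/4},\label{eq_S1}\\
\|S_\lambda P_j\|&\le C(\lambda h_j)^{-1/2},\label{eq_S2}\\
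\|1_IS_\lambda1_{I'}\|&\le Ce^{-\lambda\dist(I,I')/4}.\label{eq_S3}
\end{align}
\end{subequations}
The first two bounds also hold with $S_0$ and $S_\lambda$ replaced by their adjoints.
\end{lemm}

\begin{proof}
Let $(\partial_t-\Delta)z=g\in L^2(Q)$ with zero initial and boundary values. Then
\[
\|\partial_tz\|^2+\|\Delta z\|^2+\|\nabla z(T)\|^2=\|g\|^2.
\]
If $\bar z$ is the time average of $z$ on the intervals of level $j$, then $\|\nabla(z-\bar z)\|^2\le\|\Delta z\|\|z-\bar z\|\le Ch_j^2\|g\|^2$. Using \eqref{eq_JK} for the average in space, we get
\begin{equation}\label{eq_reg}
\|(1-P_j)\nabla z\|\le C\big(\|\nabla z\|^{3/4}(h_j\|g\|)^{1/4}+h_j\|g\|\big).
\end{equation}
For \eqref{eq_S1}, we may assume $\lambda h_j\le1$. We have $(S_0-S_\lambda)\phi=\nabla z$ with $g=\lambda^2v$. Since $\|g\|\le C\lambda\|\phi\|$ and $\|\nabla z\|\le C\|\phi\|$, the bound follows from \eqref{eq_reg}. For the adjoints, we reverse time. The additional component $z(T)$ differs from its means by at most $Ch_j\|\nabla z(T)\|\le Ch_j\|g\|$.

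For \eqref{eq_S2}, we may assume $\lambda h_j\ge1$. First let $v_0=0$, and let $\pphi$ be constant on the cells of $\KK_j$. Cellwise integration by parts in $x$ and the multiplicative trace inequality yield
\[
|(\pphi,\nabla v)|\le C\|\pphi\|\big(h_j^{-2}\|v\|^2+h_j^{-1}\|v\|\|\nabla v\|\big)^{1/2}
\le C(\lambda h_j)^{-1/2}\|\pphi\|(\lambda\|v\|+\|\nabla v\|).
\]
By \eqref{eq_energy}, this bounds both $\nabla v$ and $v(T)$ as claimed, which also covers the adjoint. Now let $\pphi=0$ and let $v_0$ be piecewise constant. An expansion in Dirichlet eigenfunctions shows that
\[
2\|\nabla v\|^2\le\min_{y\in H^1_0(\Omega)}\big(\|v_0-y\|_{L^2(\Omega)}^2+\lambda^{-2}\|\nabla y\|_{L^2(\Omega)}^2\big).
\]
Take $y:=v_0\min(1,\lambda\varrho)$, where $\varrho$ is the distance to the faces of the spatial mesh of level $j$. The right-hand side is then at most $C(\lambda h_j)^{-1}\|v_0\|^2$.

For \eqref{eq_S3}, we use the classical method of exponential weights. Let $\phi$ be supported in $I'$ and
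\[
\omega(t,x):=\tfrac14\min_{(t',x')\in I'}\big(\lambda|x-x'|+\lambda^2|t-t'|\big).
\]
Then $|\nabla\omega|\le\lambda/4$, $|\partial_t\omega|\le\lambda^2/4$, and $\omega=0$ on $I'$. Test the equation with $e^{2\omega}v$. With $a:=\lambda\|e^\omega v\|$ and $b:=\|e^\omega\nabla v\|$, this gives
\[
\tfrac34a^2+b^2\le\tfrac12ab+\|\pphi\|(b+\tfrac12a)+\tfrac12\|v_0\|^2.
\]
Hence $b\le C\|\phi\|$. The claim follows since $4\omega\ge\lambda\dist(I,I')-1$ on $I$.
\end{proof}

\begin{prop}[Compressibility]\label{prop_A}
The operators $S_0$ and $GL^{-1}$ belong to $\fA$.
\end{prop}

\begin{proof}
For $j>i$, write $S_0=(S_0-S_\lambda)+S_\lambda$ with $\lambda=(h_ih_j)^{-1/2}$. Then \eqref{eq_S1} and \eqref{eq_S2} give $\|\Pi^jS_0\Pi^i\|\le C(h_j/h_i)^{1/8}$. The adjoint bounds give the same estimate for $\Pi^iS_0\Pi^j$. For $n\in\mathbb Z$, let $S^{(n)}:=\sum_j\Pi^jS_0\Pi^{j+n}$. Its terms have orthogonal domains and orthogonal ranges, so its norm is the supremum of their norms. Hence $S_0=\sum_nS^{(n)}$ converges in norm, and it suffices to show that each $S^{(n)}$ is in $\fA$.

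Fix $n$ and $\varepsilon>0$. The term $j=0$ has finite rank. In the terms $j\ge1$, replace $S_0$ by $S_{\varepsilon/h_j}$. By \eqref{eq_S1}, this changes the operator by at most $C\varepsilon^{1/4}$. Next discard the blocks $\Pi_IS_{\varepsilon/h_j}\Pi_{I'}$, $I\in\KK_j$, $I'\in\KK_{j+n}$, for which $\dist(I,I')>Rh_j$. The number of cells of these levels within distance $\varrho h_j$ of a given one grows polynomially in $\varrho$, uniformly in $j$. By \eqref{eq_S3} and Schur's test, the discarded part tends to zero in norm as $R\to\infty$. What remains is banded. Thus $S_0\in\fA$.

Now let $L\vv=\phi=(\phi_1,\pphi_2;\phi_3)$. Let $M_1$ be the map $g\mapsto\nabla z$ in \eqref{eq_reg}, which is compact by that estimate. Set $M_2\boldsymbol y:=\boldsymbol y-S_0((A-1)\boldsymbol y;0)$. Eliminating $\ttau$, we find
\[
M_2\nabla v=S_0(-\pphi_2;\phi_3)+M_1(\phi_1-\bb{\cdot}\nabla v-cv).
\]
The last term depends compactly on $\phi$. The operator $M_2\in\fA$ is invertible. Indeed, $M_2\boldsymbol y=\boldsymbol g$ means that $\boldsymbol y=\boldsymbol g+\nabla z$, where $z$ solves the well-posed problem $\partial_tz-\ddiv(A\nabla z)=\ddiv((A-1)\boldsymbol g)$ with zero initial and boundary values. Therefore $\phi\mapsto\nabla v$ is in $\fA$. The map $\phi\mapsto v$ is compact by the Rellich or Aubin--Lions theorem. The remaining components of $G\vv$ are $\pphi_2-A\nabla v$, $\phi_1-\bb{\cdot}\nabla v-cv$, and $\phi_3$.
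\end{proof}

\subsection{Proof of Theorem~\ref{th_cba}}

By Lemma~\ref{lem_W} in the appendix, there is $\gamma<1$ such that
\begin{equation}\label{eq_W}
\|w\|_I+\|w-P_{j+n}w\|_K\le C_W\gamma^n\|w\|_K
\qquad\forall w\in W,\ K\in\KK_j,\ I\in\KK_{j+n},\ I\subset K.
\end{equation}
Let $\TT$, $\TT'$, $\phi$, and $m$ be as in \eqref{eq_Cba}, with $\|\phi\|=1$. Let $\varepsilon\in(0,1)$.

Choose $n$ with $C_W\gamma^n\le\varepsilon$, and let $\phi'$ consist of the means of $\phi$ on the cells $n$ generations below $\TT$. Then $\|\phi-\phi'\|\le\varepsilon$, and $\phi'$ is supported in $m'\le C_\varepsilon m$ such cells. Consider a field supported in one cell and constant there. Its Haar components vanish except on the cells containing that cell, and their norms decay geometrically along the ancestors. Their sum is thus at most $C$ times the norm of the field. Consequently,
\[
\sum_I\|\Pi_I\phi'\|\le\Lambda:=C\sqrt{m'}.
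\]
Let $\phi''$ be the sum of the components with $\|\Pi_I\phi'\|>\varepsilon^2/\Lambda$. There are at most $\Lambda^2/\varepsilon^2$ of them, their cells have depth at most $n$ below $\TT$, and $\|\phi'-\phi''\|\le\varepsilon$.

By Proposition~\ref{prop_A}, there is a banded operator $M$, depending only on $\varepsilon$, with $\|M-GL^{-1}\|\le\varepsilon$. Then $\psi:=M\phi''$ satisfies $\|G\xi_\phi-\psi\|\le C\varepsilon$. The set $\mathcal N:=\{I\ |\ \Pi_I\psi\ne0\}$ has at most $C_\varepsilon m$ cells. By Lemma~\ref{lem_depth}, their depth below $\TT$ is at most $C_\varepsilon$.

Let $\BB$ consist of the cells $K\in\TT'$ that contain a member of $\mathcal N$ or satisfy $h_K>\varepsilon$. The latter are bounded in number and in level. Hence $\BB$ is admissible in \eqref{eq_Cba} for all $R\ge R(\varepsilon)$. On every other cell of $\TT'$, the field $\psi$ is constant. By \eqref{eq_cell2},
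\[
E(\xi_\phi;\TT'\setminus\BB)\le C\big(\|G\xi_\phi-\psi\|+\varepsilon\|G\xi_\phi\|\big)\le C\varepsilon,
\]
with $C$ independent of $\varepsilon$. \qed

\section{Convergence and optimality of the adaptive method}\label{sec_loop}

\subsection{Linear convergence}

\begin{proof}[Proof of Theorem~\ref{th_lin}]
We first fix the constants. By Theorem~\ref{th_cba}, there is $R_1$ with $C_0\Cba(R_1)\le\sqrt\theta/8$. By (M1) and Lemma~\ref{lem_depth}, there is $R_2$ such that $\BB^+$ is admissible for $R_2$ in \eqref{eq_Cba} whenever $\BB$ is admissible for $R_1$. Set
\[
\delta:=\frac{\sqrt\theta}{24C_0},\qquad C_1:=\frac{R_2}{9\delta^2}.
\]
Choose integers $R\ge R_2$ and $n_\star$ such that $C_1C_W^2\gamma^{2R}\le\theta/16$ and $n_\star\ge(R+1)/\delta^2$.

Suppose that \eqref{eq_contr} fails at some step $a$. Then $\eta_a>0$, and we may normalize $\eta_a=1$. Let $w$ be the cellwise projection of $r_a$ onto $W$ on $\TT_a$, so that $\|w\|\le1$ and $\|r_a-w\|=\osc(\TT_a)\le\delta$. For $a\le\ell\le a+n_\star$, nestedness and \eqref{eq_orth} give $\|r_\ell-r_a\|^2=1-\eta_\ell^2<\delta^2$. Hence
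\begin{equation}\label{eq_frozen}
\|r_\ell-w\|\le2\delta,\qquad1-\delta\le\eta_\ell\le1.
\end{equation}
For a set $\cS$ of cells, write $\mu(\cS):=\sum_{K\in\cS}\|w\|_K^2$.

\emph{Step 1 (a step that marks almost only deep cells).} Call a cell \emph{shallow} if it is contained in a cell of $\TT_a$ and has depth at most $R$ below $\TT_a$. The set of all shallow cells has $\mu\le R+1$, and no cell is marked twice. So there is $\ell\in\{a,\dots,a+n_\star-1\}$ such that
\begin{equation}\label{eq_shallow}
\mu(\{K\in\MM_\ell\ |\ K\text{ is shallow}\})\le\delta^2.
\end{equation}

\emph{Step 2 (duality).} Sort the cells of $\TT_a$ by decreasing $\|w\|_K$. Let $\cS=\{K_1,\dots,K_m\}$ be the shortest initial segment with $\mu(\cS)\ge\theta/4$. It exists since $\|w\|\ge1/2$. Let $\phi$ equal $w$ on these cells and zero elsewhere. Let $\BB\subset\TT_\ell$ realize the minimum in \eqref{eq_Cba} for $\TT_a$, $\TT_\ell$, $\phi$, and $R_1$. Using \eqref{eq_frozen}, and then \eqref{eq_loc} with $\vv=\xi_\phi$, we obtain
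\[
\|\phi\|^2-2\delta\|\phi\|\le(r_\ell,\phi)=(r_\ell,L\xi_\phi)
\le\big(C_0\eta_\ell(\BB^+)+\sqrt\theta/8\big)\|\phi\|.
\]
Since $\|\phi\|\ge\sqrt\theta/2$ and $2\delta\le\sqrt\theta/8$, it follows that $\eta_\ell(\BB^+)\ge\sqrt\theta/(4C_0)=6\delta$.

\emph{Step 3 (few cells are marked).} The cells of $\BB^+$ are shallow. By \eqref{eq_frozen} and \eqref{eq_shallow}, we have $\eta_\ell(\BB^+\cap\MM_\ell)\le3\delta$, so that $\eta_\ell(\BB^+\setminus\MM_\ell)\ge3\delta$. As $\#\BB^+\le R_2m$, some unmarked cell has $\eta_K^2\ge1/(C_1m)$. Every marked cell has an indicator at least as large. Since $\eta_\ell\le1$, we conclude that $\#\MM_\ell\le C_1m$.

\emph{Step 4 (contradiction).} We split $\MM_\ell$ into three groups. The shallow cells have $\mu\le\delta^2$. The other cells contained in $K_1\cup\dots\cup K_{m-1}$ have $\mu<\theta/4$, by the choice of $m$. Each remaining cell $I$ lies more than $R$ generations below a cell $K\in\TT_a$ with $\|w\|_K^2\le\|w\|_{K_m}^2\le1/m$. By \eqref{eq_W}, it satisfies $\|w\|_I^2\le C_W^2\gamma^{2R}/m$. By Step~3, the third group therefore has $\mu\le\theta/16$. Now \eqref{eq_dorfler} and \eqref{eq_frozen} give
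\[
\sqrt\theta(1-\delta)\le\eta_\ell(\MM_\ell)\le\mu(\MM_\ell)^{1/2}+2\delta\le\tfrac{\sqrt5}4\sqrt\theta+3\delta.
\]
This is impossible because $\delta\le\sqrt\theta/24$. Thus \eqref{eq_contr} holds. As $(\eta_\ell)$ is nonincreasing, it implies \eqref{eq_intro_lin} when the oscillation vanishes.
\end{proof}

\subsection{Instance optimality}

The next lemma is a version with two comparison meshes of an argument of Stevenson \cite{Ste07}. We set $\theta_\star:=C_0^{-2}$.

\begin{lemm}[Number of marked cells]\label{lem_marked}
For $\theta<\theta_\star$, there is $\kappa>0$ with the following property. If two meshes satisfy $\eta(\TT'),\eta(\TT'')\le\kappa\eta_\ell$, then
\[
\#\MM_\ell\le C\#\{K\in\TT_\ell\ |\ K\text{ is split in both }\TT'\text{ and }\TT''\}.
\]
\end{lemm}

\begin{proof}
We may assume $\eta_\ell>0$. Let $\cS$ be the set on the right. On each cell of $\TT_\ell\setminus\cS$, at least one of $\uu_{\TT'}$ and $\uu_{\TT''}$ belongs to $\XX$. Hence
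\[
E(\uu;\TT_\ell\setminus\cS)\le\|G(\uu-\uu_{\TT'})\|+\|G(\uu-\uu_{\TT''})\|\le C\kappa\eta_\ell.
\]
Apply \eqref{eq_loc} to $\vv=\uu-\uu_{\TT_\ell}$, which has the same errors $e_K$ as $\uu$ on $\TT_\ell$. This gives $\eta_\ell\le C_0\eta_\ell(\cS^+)+C\kappa\eta_\ell$. If $C\kappa\le1-C_0\sqrt\theta$, then $\cS^+$ satisfies \eqref{eq_dorfler}. Since $\MM_\ell$ has minimal cardinality, $\#\MM_\ell\le\#\cS^+\le C\#\cS$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_opt}]
Decrease $\kappa$ so that $\sqrt2\kappa\le\delta$. Suppose that $\eta(\TT)<\kappa\eta_n$. We show that
\begin{equation}\label{eq_count}
\sum_{\ell<n}\#\MM_\ell\le CN(\TT).
\end{equation}
Lemma~\ref{lem_marked} with $\TT'=\TT''=\TT$ already gives
\begin{equation}\label{eq_single}
\#\MM_\ell\le CN(\TT)\qquad\forall\ell\le n.
\end{equation}

For piecewise analytic data, set $a:=0$. Otherwise, let $a\le n$ be the first index with $\sum_{\ell<a}\#\MM_\ell\ge2N(\TT)$. If there is none, \eqref{eq_count} holds. By \eqref{eq_single}, the steps before $a$ contribute at most $CN(\TT)$ to \eqref{eq_count}. Moreover, Lemma~\ref{lem_tree} gives $\osc(\TT_a)\le\sqrt2\osc(\TT)\le\sqrt2\eta(\TT)\le\delta\eta_n$. In both cases, \eqref{eq_contr} therefore applies at every step $\ell$ with $a\le\ell\le n$.

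Fix a multiple $\nu$ of $n_\star$ with $(1-\delta^2)^{\nu/n_\star}\le\kappa^2$. For $a\le\ell\le n-\nu$, we have $\eta_{\ell+\nu}\le\kappa\eta_\ell$, and Lemma~\ref{lem_marked} yields
\[
\#\MM_\ell\le C\#\{K\in\TT_\ell\setminus\TT_{\ell+\nu}\ |\ K\text{ is split in }\TT\}.
\]
A given cell belongs to $\TT_\ell\setminus\TT_{\ell+\nu}$ for at most $\nu$ values of $\ell$. These steps thus contribute at most $C\nu N(\TT)$. At most $\nu$ steps remain, and they are covered by \eqref{eq_single}. This proves \eqref{eq_count}.

Data refinement at most doubles the number of cells passed to {\tt refine}. By Lemma~\ref{lem_closure}, we obtain $N(\TT_n)\le C_2N(\TT)$. Take $C_{\rm opt}>\max(C_2,1/\kappa)$. The premise of \eqref{eq_opt} would then force $\TT=\TT_n=\TT_0$, which contradicts $\eta(\TT)<\kappa\eta_n$. So this premise implies $\eta(\TT)\ge\kappa\eta_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_rates}]
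Apply \eqref{eq_opt} to the best mesh with at most $N(\TT_n)/C_{\rm opt}$ split cells. This gives the first bound. For the second, let $\eta_n>0$ and use \eqref{eq_intro_lin}:
\[
\sum_{\ell\le n}\#\TT_\ell\le C_s|\uu|_s^{1/s}\sum_{\ell\le n}\eta_\ell^{-1/s}
\le C_s|\uu|_s^{1/s}\eta_n^{-1/s}\sum_{i\ge0}\rho^{i/s}.\qedhere
\]
\end{proof}

\section{Conclusions}\label{sec_concl}

For piecewise analytic data, the least-squares functional alone steers an adaptive method that converges linearly and is instance optimal. This holds for elliptic problems and for space-time discretizations of parabolic problems, from any admissible initial mesh. Equilibration localizes the residual, and duality replaces the estimator reduction that the functional lacks.

Some restrictions remain. Optimality needs a small bulk parameter, the discrete problems are solved exactly, and we have not tracked the dependence of the constants on the degrees or on the wavenumber. In the parabolic case, the spatial degree is at least $d+1$, and the competing meshes obey the same parabolic scaling as the computed ones. Lower degrees, and independent refinement in space and time, are left open.

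\appendix

\section{Auxiliary results on meshes and data}\label{sec_app}

The first lemma follows the argument of \cite{BDD,Ste08}. We include it to cover prisms.

\begin{lemm}[Mesh closure]\label{lem_closure}
Let $\TT$ be obtained from $\TT_0$ by calls of {\tt refine}, and let $\MM$ be the set of all cells passed to these calls. Then $N(\TT)\le C\#\MM$.
\end{lemm}

\begin{proof}
Let $I$ be split in $\TT$, and let $K_1\in\MM$ be associated with $I$ by (M2). As long as $K_i\notin\TT_0$, let $K_{i+1}\in\MM$ be associated with the parent of $K_i$. The calls involved are strictly earlier each time, so the $K_i$ are distinct and the chain ends in $\TT_0$. Moreover, $h_{K_{i+1}}\le2h_{K_i}$ and $\dist(K_i,K_{i+1})\le Ch_{K_i}$. Stop the chain as soon as $\sum_ih_{K_i}\ge h_I$. This shows that
\[
1\le\sum\big\{h_K/h_I\ \big|\ K\in\MM,\ h_K\le2h_I,\ \dist(I,K)\le Ch_I\big\}.
\]
Now sum over $I$. A given $K$ occurs for boundedly many cells $I$ of each level, so its total contribution is a bounded geometric series.
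\end{proof}

\begin{lemm}[Inverse inequalities for analytic functions]\label{lem_W}
Estimate \eqref{eq_W} holds.
\end{lemm}

\begin{proof}
It suffices to treat a finite-dimensional space of scalar functions that are holomorphic on a connected complex neighborhood of an initial cell $K_0$. Bottom faces are handled in the same way. For $z\in K_0$, let $M(z,\varrho)$ be the maximum of $|w|$ on the polydisc centered at $z$ with radius $\varrho$ in each space variable and $\varrho^2$ in time. Fix a small $\varrho_0$. By compactness and the identity theorem, $M(z,2\varrho_0)\le CM(z,\varrho_0)$ for all $z$ and $w$. By Hadamard's theorem, $\log M(z,\varrho)$ is convex in $\log\varrho$. Hence $M(z,2\varrho)\le CM(z,\varrho)$ for all $\varrho\le\varrho_0$.

Rescale a small cell to unit size, and normalize $w$ to have maximum one on a fixed polydisc that contains it. By the doubling inequality, the resulting functions form a normal family with no zero limit. Their $L^2$ norms on the inscribed balls of the rescaled cells are therefore bounded below. Thus $\|w\|_{W^{1,\infty}}\le C\|w\|_{L^2}$ on each rescaled cell. For the finitely many large cells, this holds by equivalence of norms. Estimate \eqref{eq_W} follows, since the volumes and diameters of descendants decay geometrically.
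\end{proof}

The next lemma and its argument are due to Binev \cite{Bin}.

\begin{lemm}[Data approximation]\label{lem_tree}
Let $\TT$ and $\TT'$ be meshes. If $Z_1,\dots,Z_i$ are split in $\TT'$ and $i\ge2N(\TT)$, then $\osc(\TT')^2\le2\osc(\TT)^2$.
\end{lemm}

\begin{proof}
Write $o_K:=\osc_K^2$. This is at least the sum of $o_I$ over any non-overlapping descendants $I$ of $K$. Let $\mathcal Z$ be the partition after $i$ replacements, so that $\osc(\TT')\le\osc(\mathcal Z)$. Let $t$ be the largest priority in $\mathcal Z$. We may assume $t>0$.

Each $K\in\mathcal Z$ with $o_K>0$ satisfies $o_K\le t\sum_{I\supseteq K}o_K/o_I$. Summing over those $K$ that are split in $\TT$ and exchanging the sums, we get at most $tN(\TT)$. The other cells of $\mathcal Z$ lie in cells of $\TT$. Hence $\osc(\mathcal Z)^2\le tN(\TT)+\osc(\TT)^2$.

The cells $Z_1,\dots,Z_i$ have priority at least $t$. If $K$ is one of them and contains $n(K)$ of them, induction from the finest cells gives
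\[
n(K)\le1+o_K\Big(\frac1t-\sum_{I\supseteq K}\frac1{o_I}\Big)=o_K\Big(\frac1t-\sum_{I\supsetneq K}\frac1{o_I}\Big)\le\frac{o_K}t.
\]
At least $i-N(\TT)\ge N(\TT)$ of these cells lie in cells of $\TT$. Thus $tN(\TT)\le\osc(\TT)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_rough}]
An \emph{atom} on a cell $I$ is a function supported in $I$, of degree at most $p-1$ on both children, and orthogonal to $\PP_{p-1}$. Its \emph{mass} is its squared $L^2$ norm. Let $m$ be an integer with $m^{-2}\le\theta/2$, and choose pairwise disjoint cells $K_0,\dots,K_m,K_*$ of one level. For large $j$ and $n$, let $f$ be the sum of the following atoms:
\begin{itemize}
\item one of mass $\theta-m^{-2}$ on a cell of level $n$ in $K_0$;
\item one of mass $m^{-3}$ on a cell of level $n$ in each of $K_1,\dots,K_m$;
\item atoms of equal mass, with total mass $1-\theta$, on all cells of level $j$ in $K_*$.
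\end{itemize}
Then $\|f\|=1$. As long as no cell carrying an atom is split, the discrete solution is zero and $\eta_K=\|f\|_K$. The cells with $\eta_K^2\ge m^{-3}$ already satisfy \eqref{eq_dorfler}, so only such cells are marked. Those that overlap $K_*$ have level at most $C_m$, and hence form a set whose size depends only on $m$. By (M2), if $j$ is large in terms of $m$, no cell carrying an atom is split in $\TT_n$. Thus $\eta_n=1$.

In all but $C_m$ of the first $n$ steps, no marked cell overlaps $K_*$. In these steps, \eqref{eq_dorfler} forces the marking of the cells containing all $m+1$ atoms of level $n$. Hence $N(\TT_n)\ge m(n-C_m)$.

Now increase $j$ so that $h_j^{1/4}\le1/m$. Let $\TT$ be obtained from $\KK_{j+1}$ by refining until the cell carrying the atom in $K_0$ is split. By Lemma~\ref{lem_closure}, $N(\TT)\le Cn+C_m$. On each $K\in\TT$, approximate $u$ by an affine function, and $\sig$ by its mean plus a Raviart--Thomas function with divergence $\pi f$ and norm at most $Ch_K\|f\|_K$. Proposition~\ref{prop_rec} and \eqref{eq_JK} then give
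\[
\eta(\TT)\le CE(\uu;\TT)\le C\big(\|f-\pi f\|+h_j^{1/4}\big)\le C/m.
\]
For large $n$, we thus have $N(\TT)\le(C/m)N(\TT_n)$ and $\eta(\TT)\le(C/m)\eta_n$, with $C$ independent of $m$. Since $m$ can be taken arbitrarily large, the claim follows.
\end{proof}

\end{document}
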